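# Minimum dilatations of pseudo-Anosov maps on surfaces with many punctures

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus $g\ge2$ and all sufficiently large $n$, we determine the minimum dilatation $\delta_{g,n}$ of a pseudo-Anosov map on the genus $g$ surface with $n$ punctures. The answer depends on the common factors of $n$ and $g-1$. We also prove that $\log\delta_{g,n}\asymp\log(2+n/g)/(g+n)$, with absolute constants, for all $g\ge2$ and $n\ge0$.

## 1. Introduction

Let $\delta_{g,n}$ be the least dilatation of an orientation-preserving pseudo-Anosov map on the genus $g$ surface with $n$ punctures. Then $l_{g,n}=\log\delta_{g,n}$ is the length of the shortest closed Teichmüller geodesic in moduli space.

**Previous results.** Tsang and Zeng [TZ] computed $\delta_{0,n}$ for all but six values of $n$. In positive genus only finitely many values were known, such as $\delta_{2,0}$ [CH]. For $g\ge2$ the following estimates were available.

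- Penner [Pe] proved $l_{g,0}\asymp1/g$.
- Tsai [Ts] proved $l_{g,n}\asymp\log n/n$ for fixed $g$.
- Kin and Takasawa [KT] proved $\limsup_n n\,l_{g,n}/\log n\le2$ for infinitely many $g$. They asked whether the limit exists and what its value is.
- Valdivia [Va] proved $l_{g,n}\asymp1/g$ along each rational ray $g=rn$. Yazdi [Y2] proved this uniformly for $g\ge Cn\log^2n$.
- Yazdi [Y1] proved $l_{g,n}\ge C_\alpha g^{-2-\alpha}\log|\chi|/|\chi|$. He conjectured that the factor $g^{-1}$ suffices, and asked for the behaviour of $l_{g,n}$ as a function of both variables.

**New results.**

**Theorem A.** *Let $g\ge2$, and let $b$ be the largest divisor of $g-1$ coprime to $n$. For all $n\ge n_0(g)$, the number $\delta_{g,n}$ is the unique root $x>1$ of*
$$(x^b-1)(x^n-1)(x^{n+b+2g-2}+1)=2x^{n+b+g-1}.$$
*This root is an upper bound for $\delta_{g,n}$ for every $n\ge1$.*

With $x=e^h$ the equation reads $\Phi(b,n,h)=1$, where
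$$\Phi(b,n,h)=4\sinh\frac{bh}2\,\sinh\frac{nh}2\,\cosh\frac{(n+b+2g-2)h}2$$
is increasing in each variable. It follows that
$$\delta_{g,n}^{\,n}\sim\frac{2n}{b\log n},\qquad \lim_{n\to\infty}\frac{n\,l_{g,n}}{\log n}=1.$$
This answers the question of Kin and Takasawa. It also shows that, for $g\ge3$, the sequence $\delta_{g,n}$ is not eventually monotone in $n$.

**Theorem B.** *There is an absolute constant $C$ such that, for all $g\ge2$ and $n\ge0$,*
$$\frac1C\,\frac{\log(2+n/g)}{g+n}\le l_{g,n}\le C\,\frac{\log(2+n/g)}{g+n}.$$

This answers Yazdi's question and implies his conjecture. We do not estimate $n_0(g)$, and we obtain nothing new for closed surfaces.

**Method.** As in [Ts, Y1, TZ], the Lefschetz formula supplies a short periodic orbit. Our main new tool is a packing inequality for convex hulls of the singularities visible from that orbit (§2). These hulls are analogues of Klein's sails in the theory of continued fractions. Near-equality forces a torus transverse to the suspension flow (§4). We then use reciprocity of a dynamical polynomial, in the spirit of [Mc2, HT], to find the exact minimum (§§5–6). The examples (§3) come from fibered cones, as in [Mc1, KT], and generalize the Whitehead link examples of [KKT].

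**Conventions and standard facts.** Punctures are marked points on a closed surface $S$. A pseudo-Anosov map $f$ has dilatation $\lambda=e^h$ and acts by $\pm\operatorname{diag}(\lambda,\lambda^{-1})$ in flat coordinates. If $k_x$ is the number of prongs at $x$, then $\sum(k_x-2)=4g-4$, and every 1-prong is marked. We use the following facts.

1. The entropy of a homeomorphism bounds that of each pseudo-Anosov piece of its class relative to any finite invariant set. The dilatation is the growth rate of conjugacy classes [FLP, Bo].
2. On a fibered cone, $|\chi|$ of the fiber is the Thurston norm and is linear [Th]. Entropy is continuous and homogeneous of degree $-1$ there [F1].
3. An integral class that is positive on all closed orbits of a pseudo-Anosov suspension flow is dual to a cross-section, whose return map is pseudo-Anosov [F2; FLP, Exposé 14].

## 2. A packing inequality

**Lemma 1.** *If $g\ge2$, there is a periodic point $z$ with at least two prongs, all fixed by $f^K$ for some $K\le60g$.*

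*Proof.* Let $\Delta(t)=\det(1-tf_*|H_1(S))$. The Lefschetz formula gives
$$\zeta(t):=\frac{\Delta(t)}{(1-t)^2}=\prod_\gamma\frac{(1-t^{K_\gamma})^{j_\gamma k_\gamma/K_\gamma}}{1-t^{j_\gamma}}.\tag{1}$$
Here $\gamma$ runs over periodic orbits, $j_\gamma$ is the period, $k_\gamma$ is the number of prongs, and $K_\gamma$ is the period of a prong. Orbits of 1-prongs contribute $1$.

Suppose the lemma fails. Then $\zeta=\sum a_mt^m$ agrees through degree $60g$ with a product $\prod_\nu(1-t^{j_\nu})^{-1}$, where $j_1\le j_2\le\cdots$. The polynomial $\Delta\prod_{i<\nu}(1-t^{j_i})$ differs from $(1-t)^2$ in some degree not exceeding its own. This gives successively $j_1\le2g$, $j_2\le4g$ and $j_3\le8g$.

Since $\Delta$ is reciprocal, $a_m=(m+1-g)\Delta(1)$ for $m\ge2g$. Taking $m$ to be a multiple of $j_1$ shows that $\Delta(1)>0$. For $m=60g$, logarithmic differentiation gives
$$m^2\Delta(1)\ge ma_m\ge\sum_{\nu=1}^3j_\nu\sum_{i\ge1}a_{m-ij_\nu}\ge\tfrac32(m-10g)^2\Delta(1).$$
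This says $3600\ge3750$, a contradiction. ∎

### Sails

Let $Z$ be a finite invariant set containing all marked and singular points. Let $Q$ be a quadrant at a point $z\in Z$. Call it *red* or *blue* according to the sign of the slopes of its rays; $f$ preserves colours. If $Q$ has period $K$, put $\Lambda=\lambda^K$ and $\varepsilon=\Lambda-1$.

Develop $Q$ along rays into $\{x,y>0\}$, recording on each ray the first point of $Z$, if there is one. The recorded set is nonempty, locally finite, and invariant under $D=\operatorname{diag}(\Lambda,\Lambda^{-1})$. The boundary of its convex hull is a polygonal line asymptotic to the axes, called the *sail*. The open region $\Omega$ between the axes and the sail maps by a local isometry to $S\setminus Z$.

A *mark* is a quadrant together with a recorded point $v=(x,y)$ on its sail. Consecutive marks are joined by *edges*. At the image of $v$ in $Z$, the directions into $\Omega$ form an open *sector*, of angle in $[\pi,3\pi/2)$. It contains a *central quadrant*, occupied by the rectangle $[0,x]\times[0,y]$, and parts of the two neighbouring quadrants. The mark is a *corner* if the angle exceeds $\pi$.

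Convexity and $D$-invariance give two facts.

- **(S1)** A segment from $v$ into its sector, of width less than $x$ and height less than $y$, stays in $\Omega$. In particular it cannot end in $Z$.
- **(S2)** The edges at $v$ have width at most $\varepsilon x$, height at most $\varepsilon y$, and absolute slope in $[\Lambda^{-1}y/x,\ \Lambda y/x]$.

Put $\tau=\frac12\log(x/y)$ and $\ell=\log(1/(10\varepsilon))$. A mark is *balanced* if $|\tau|<\ell/2$; this forces $\varepsilon<1/10$. Since $f$ increases $\tau$ by $h$, each $f$-orbit of marks contains at least $\ell/h-1$ balanced marks.

**Lemma 2.** *Distinct balanced marks have disjoint sectors, and their edges do not cross. A point with $k$ prongs carries at most $k-1$ balanced corners.*

*Proof.* By (S1) and (S2), an edge of a balanced mark cannot point into that mark's own sector. So there is no balanced corner at a 1-prong, and balanced sectors are embedded.

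Take balanced marks $\mu,\mu'$. Then $100\varepsilon\varepsilon'e^{2|\tau-\tau'|}<1$, so after interchanging them we may assume
$$10\varepsilon'x'<x,\qquad 10\varepsilon'y'<y.$$
If an edge of $\mu'$ crossed an edge of $\mu$, one of its endpoints would lie in the region $\Omega$ of $\mu$. This is impossible.

Suppose the sectors $\sigma,\sigma'$ overlap. By (S1), neither edge of $\mu'$ points into $\sigma$, so $\sigma\subset\sigma'$. The central quadrants therefore agree. By (S2), the ratios $y/x$ and $y'/x'$ differ by a factor of at most $\Lambda\Lambda'<1.21$.

Neither rectangle contains the far corner of the other in its interior, because that corner lies in $Z$. Hence $x/x'$ and $y/y'$ both lie in $[1/1.21,\,1.21]$. Now (S1) applies in both directions, so $\sigma=\sigma'$ and the marks share their edges.

At the other end of a shared edge, the slopes are again comparable by (S2), and the same argument applies. Inductively the two sails coincide. So do their asymptotes, and thus $\mu=\mu'$.

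The last assertion follows because the total angle at a $k$-prong is $k\pi$. ∎

Let $n_k$ be the number of $k$-prongs in $Z$. The number of balanced corners is at most
$$n_2+\sum_{k\ge3}(k-1)n_k=n_2+2n_1+8g-8-\sum_{k\ge4}(k-3)n_k.\tag{2}$$

**Proposition 3.** *Every pseudo-Anosov map of genus $g\ge2$ with $n$ punctures satisfies*
$$\lambda^{n+34g}(\lambda^{60g}-1)\ge\tfrac1{10}.$$

*Proof.* Let $Z$ consist of the marked points, the singular points, and the orbit from Lemma 1. That orbit has a red and a blue orbit of corners. By (2), $2(\ell/h-1)\le2n+68g-8$, which gives the inequality. ∎

If $60gh\ge1$, the lower bound of Theorem B is immediate. Otherwise, with $X=n+34g$, Proposition 3 gives $hXe^{hX}\ge X/(1200g)$. Hence $hX\ge c\log(2+n/g)$ for an absolute $c>0$. This proves the lower bound of Theorem B. For fixed $g$ and $n\to\infty$ we also obtain
$$\lambda^nh\ge c_g>0,\qquad nh\ge(1-o(1))\log n.\tag{3}$$

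## 3. The examples

### Necklaces

A *necklace* is a 3-manifold obtained by gluing one or more pieces cyclically along tori. Each piece is Seifert fibered over an annulus with either one hole or one cone point, and the Seifert fibers do not match across any gluing torus. Let $\xi$ be the class dual to a gluing torus. The base orbifolds contain no essential non-peripheral simple closed curves. Hence every incompressible non-peripheral torus is isotopic to a gluing torus.

**Lemma 4.** *Let the mapping torus of $F$ be a necklace, and let $\gamma$ be a periodic orbit with $\xi(\gamma)\ne0$. For some $\nu\ge1$ dividing $\xi(\gamma)$, the map $F$ is isotopic to a map that is pseudo-Anosov relative to an orbit of homology class $[\gamma]/\nu$, and whose entropy is at most that of $F$. If $\xi(\gamma)=1$, the class of $F$ relative to $\gamma$ is itself pseudo-Anosov.*

*Proof.* The class relative to $\gamma$ is not periodic, because a necklace is not Seifert fibered. Consider a reducing curve. If it is essential and non-peripheral in the unmarked fiber, its suspension yields an incompressible non-peripheral torus missing $\gamma$. If it is peripheral, then $\gamma$ is homotopic into the boundary. Both cases contradict $\xi(\gamma)\ne0$.

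So its orbit bounds discs, each containing the same number (at least two) of points of $\gamma$. Collapsing these discs divides the class of $\gamma$ by that number. Repeat until the class is pseudo-Anosov. The entropy bound is fact 1. ∎

Let $T$ be a torus with a marked point, and let $c,d$ be a standard basis of the group of the punctured torus. A *block* is $T\times[0,1]$ minus a neighbourhood of $c\times\{1/2\}$. It is homeomorphic to (pair of pants)$\times S^1$, with fiber $c$. After removing the marked vertical arc, its group is $\langle c,d,m\mid [c,m]\rangle$. The bottom basis is $(c,d)$ and the top basis is $(c,dm)$.

Let $(U,V)$ be a positively oriented basis of $\langle c,d\rangle$ such that $U$ has nonzero exponent sum in $d$. Glue blocks cyclically, sending each top basis to a conjugate of $(U,V)$. This gives a necklace $X$ in which the marked arcs form a knot $q$ with $\xi(q)=1$. In $\pi_1(X\setminus q)$ we have
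$$m_i=c_im_ic_i^{-1},\qquad c_i=s_iU_{i+1}s_i^{-1},\qquad d_i=s_iV_{i+1}s_i^{-1}m_i^{-1}.\tag{4}$$
Here $s_i=1$, except at the last gluing, where it is the stable letter $s$.

Every class $\beta$ with all $\beta(c_i)>0$ and $\beta(q)>0$ is fibered, with fibers transverse to $q$. To see this, take linear gluing maps and represent $\beta$ by a closed form that is linear near the gluing tori. Average it over the circle action on each block. The result is nonzero in a horizontal direction at every point. Adding the differential of a function of the height makes it positive on $q$.

For integral $\beta$, the unmarked fiber has Euler characteristic $-\sum\beta(c_i)$. It has $\gcd(\beta(c_i),\beta(m_i))$ boundary components on the $i$-th boundary torus.

### A bound on the dilatation

Let $\beta$ be the primitive fibration class of a pseudo-Anosov mapping torus. Suppose its group is generated by a finite set $E$ and an element $s$ with $\beta(s)>0$. For each $a\in E$ fix a relation $a=W_a$.

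The *height* of a letter $a\in E$ in a word is $\beta$ of the prefix before it. The height of $a^{-1}$ is $\beta$ of the prefix including it. Let $A(t)_{a,a'}$ be the sum of $t^{\rm height}$ over the occurrences of $a'^{\pm1}$ in $W_a$.

**Lemma 5.** *If $0<t<1$ and $A(t)$ has spectral radius less than $1$, then $\lambda\le1/t$.*

*Proof.* Choose $\omega>0$ with $A(t)\omega<\omega$. Give a letter $a^{\pm1}$ of height $i$ the weight $\omega_at^i$.

Fix a word in $\ker\beta$ and a large number $H$. Repeatedly replace letters $a^{\pm1}$ of height less than $H$ by $W_a^{\pm1}$. Each step lowers the total weight by at least a fixed multiple of $t^H$, so the process stops. The final word has $O(t^{-H})$ letters from $E^{\pm1}$, all of height $H+O(1)$.

After cancelling powers of $s$, this word has the form $s^jWs^{-j}$. Here $\beta(s^j)=H+O(1)$, the length of $W$ is $O(t^{-H})$, and $\beta$ is bounded on the prefixes of $W$. So $W$ has length $O(t^{-H})$ in $\ker\beta$. The growth rate of the monodromy is therefore at most $1/t$. ∎

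### The upper bound in Theorem A

Let $b\mid g-1$ and $\gcd(b,n)=1$. Put $G=1+(g-1)/b$ and $k=2G-1$. Use one block, with
$$B=c^{-1}d,\qquad W=dB^{G-2},\qquad V=BW,\qquad U=WV.$$
Then $(U,V)$ is a basis, and $UVU^{-1}V^{-1}=c^{-1}(cdc^{-1}d^{-1})c$. So we may take $s=qc$. The values
$$\beta(c)=bk,\qquad\beta(d)=b(k-1),\qquad\beta(m)=b(1-G),\qquad\beta(q)=n$$
define a primitive fibered class.

The fiber has $b$ boundary components. Filling along them gives a closed necklace with a cone point of order $k\ge3$. Its fiber has Euler characteristic $b-bk=2-2g$. By Lemma 4, the monodromy is pseudo-Anosov relative to the $n$ points of $q$.

Write $x=t^b$, $Y=t^nx^k$ and $[i,j]=x^i+\dots+x^j$. In the order $c,d,m$, the relations (4) give
$$A(t)=\begin{pmatrix}YU_c&YU_d&0\\YV_c&YV_d&x^{k-1}\\1+x^{1-G}&0&x^k\end{pmatrix},$$
where
$$U_d=[1-G,G-1],\qquad U_c=U_d-1-x^{G-1},$$
$$V_d=x^{-k}+[1-G,-1],\qquad V_c=V_d-x^{-1}.$$
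Since $U_cV_d-U_dV_c=-x^{-k}$, expanding the determinant gives
$$\frac{\det(I-A(t))}{1-x^k}=(1-t^n)(1+t^{n+b+2g-2})-\frac{2t^{n+b+g-1}}{1-t^b}.\tag{5}$$
Every closed path in the graph of $A$ has positive degree in $t$. So the spectral radius tends to $0$ with $t$, and it stays below $1$ until (5) first vanishes. At $t=e^{-h}$, this vanishing means $\Phi(b,n,h)=1$. Lemma 5 gives the upper bound. ∎

### The upper bound in Theorem B

The case $n=0$ is Penner's theorem.

**The range $1\le n\le\epsilon g$, for a small absolute $\epsilon$.** Choose a pseudo-Anosov pure 2-strand braid in $S_2\times S^1$ whose strands $l_1,l_2$ project to the same primitive class $\gamma\in H_1(S_2)$. Such braids form a coset of an infinite normal subgroup of the mapping class group. The coset contains a pseudo-Anosov class, of the form $\psi_1^N\phi\psi_2^N$ for suitable independent pseudo-Anosov elements $\psi_i$ of the subgroup [Iv].

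Since $l_1-l_2$ is null-homologous, the link exterior has an integral class $\eta$ with values $1,-1$ on the two meridians. Let $\bar\beta\in H^1(S_2\times S^1;\mathbb Z)$ take the value $a'$ on $S^1$ and $a-a'$ on $\gamma$. Let it take the value $1$ on a second basis element of $H_1(S_2)$, and $0$ on the other two.

The class $\beta=\bar\beta+n\eta$ is primitive. If it lies in the fibered cone, its norm is $2a'+2a+\kappa n$ for a fixed integer $\kappa$. If also $n\mid a$, its fiber has $n$ boundary components on each cusp. The case $n=1$ shows that $\kappa$ is even. Set
$$a=n\lfloor g/(2n)\rfloor,\qquad a'=g-1-a+n-\kappa n/2.$$
Then $\beta=\frac g2\beta_0+O(n)$, where $\beta_0$ is the original fibration. For small $\epsilon$, the class $\beta/g$ lies in a fixed compact subset of the cone. The fiber has genus $g$, and the entropy is $O(1/g)$.

The total number of prongs on a cusp is a positive linear function on the cone, so it is at least a constant times $g$. Each puncture therefore has at least two prongs if $\epsilon$ is small. Fill in the $n$ punctures on the second cusp.

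**The range $n\ge\epsilon g$.** Discarding finitely many pairs $(g,n)$, assume $n\ge4$. Put $\sigma=2g+1$, and choose the sign so that
$$k_1=\frac{\sigma\pm1}2,\qquad k_2=k_3=\frac{\sigma\mp1}4$$
are integers. They sum to $\sigma$, are coprime to $\sigma$, and are at least $\sigma/5$.

Use three blocks with $(U,V)=(d,c^{-1})$. Let $\beta(c_i)=k_i$ and $\beta(q)=n-3$. Then $\beta(m_i)=k_i-\sigma$. So the fiber has genus $g$, three boundary components and $n-3$ marked points. Its monodromy is pseudo-Anosov by Lemma 4.

Let $t=e^{-u/\sigma}$ with $0<u\le1$. All heights in (4) are $O(\sigma)$, except those of letters between $s$ and $s^{-1}$, which are $n+O(\sigma)$. For a large absolute constant $C$, take weights satisfying
$$\omega_{m_i}=\frac Cu\,\omega_{c_i},\qquad\omega_{d_i}=\frac{C^2}u\,\omega_{c_i},\qquad\omega_{c_1}=\frac{C^3}u\,\omega_{c_2},\qquad\omega_{c_2}=\frac{C^3}u\,\omega_{c_3}.$$
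Then $A(t)\omega<\omega$, provided $C^9t^n\le u^3$. With $R=n/\sigma$, this holds for $u=3\log R/R$ once $R$ exceeds an absolute constant. Lemma 5 gives $h\le3\log R/n$.

For the remaining values of $R$, the class $\beta/g$ lies in a compact subset of the orthant $\{\beta(c_i)>0,\ \beta(q)>0\}$. This orthant lies in one fibered cone, so $h=O(1/g)$. Theorem B is proved. ∎

## 4. The structure of nearly minimal maps

From now on $g$ is fixed. A sequence of pseudo-Anosov maps with $n\to\infty$ is *efficient* if $nh\le(1+o(1))\log n$. By (3), we then have $nh\sim\log n$. Minimizers are efficient by §3. All statements below hold for large $n$ along an efficient sequence.

Let $M$ be the mapping torus of $f$ on the closed surface, with fibration class $\beta$. Take $z$ from Lemma 1, with period $j$, with $k$ prongs, and with prong period $K$. Let $Z$ consist of its orbit and all marked and singular points. We also write $z$ for the corresponding closed orbit of the flow.

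A *cycle* is either a periodic orbit outside $Z$, or an $f$-orbit of unstable prongs at points of $Z$. Each cycle determines a loop in $M$, whose *length* is its $\beta$-value.

**Proposition 6.**

1. *The orbit $z$ carries a single cycle, so $K=jk$. Every other cycle has length at least $n^{1-o(1)}$.*
2. *There is an immersed torus $\Sigma$, transverse to the flow, that meets the orbits of $Z$ in exactly two points. One lies on an orbit $q$ of 1-prongs, the other on an unmarked orbit $p\ne z$ of 3-prongs. Every orbit meeting a region $\Omega$ of $z$ meets $\Sigma$. Some point of $p$ carries a red and a blue balanced mark of $z$, with opposite central quadrants.*
3. *$M$ is a necklace with one piece, and $\Sigma$ represents $\xi$, suitably oriented. Its regular and singular Seifert fibers have lengths $K$ and $j$, and $K-j=2g-2$.*

*Proof of 1.* Each orbit of corners of $z$ contributes $(1+o(1))n$ balanced corners, while (2) is at most $2n+O(1)$. So there is exactly one such orbit of each colour. In particular $K=jk$, and each sail has one corner modulo $D$.

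Suppose another cycle has length at most $n^{1-c}$, with $c>0$ fixed. Adding its points to $Z$ increases (2) by $o(n)$. But the cycle supplies at least $(c-o(1))n$ further balanced corners, which is impossible.

*Proof of 2.* In this proof we use only marks of $z$. Near-equality in (2) shows that:

- there are $n-o(n)$ 1-prongs;
- there are $n+o(n)$ 3-prongs, and all but $o(n)$ of them carry two balanced corners;
- the remaining points of $Z$ have total angle $o(n)$.

The corners of each colour therefore lie on an unmarked orbit of 3-prongs, of period at least $n/2-o(n)$.

*Every mark is a corner.* Otherwise there is an orbit of marks of angle $\pi$, about $n$ of them balanced. By Lemma 2 there is room for them only at 1-prongs. At such a mark the sail doubles back, so its two neighbours map to the same point. Choose one adjacent to a corner. Its neighbours are then consecutive corners $v,Dv$. Their image has period dividing $K$, a contradiction.

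*Finding a bigon.* The edges joining balanced marks form an embedded graph $\Gamma$ in $S$. They do not cross, by Lemma 2, and they are distinct because their slopes differ. The graph has $(2+o(1))n$ edges, at most $n+O(1)$ vertices, and no loops. By Euler's formula, at least $n-o(n)$ of its faces are discs.

Each edge has an inner side, facing $\Omega$, and an outer side. No edge enters a balanced sector, so the inner sides belong to at most $2K$ faces. The other faces have at most $(2+o(1))n$ sides in total. Hence $n-o(n)$ of them are bigons.

By Gauss–Bonnet, each bigon contains a 1-prong. By the counts above, some bigon $B$ contains exactly one point of $Z$. This point is a 1-prong, and the two angles of $B$ sum to $\pi$. Let $q$ be its orbit, and let $p$ be the orbit of the vertices of $B$.

Orient each edge from $v$ to $Dv$. The two sides of $B$ have the same initial vertex, since otherwise that vertex would have period dividing $2K$. So $B$ lies to the left of one side and to the right of the other. Red and blue edges have $\Omega$ on opposite sides. Thus one side of $B$ is red and the other is blue.

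*Building the torus.* The bigons $f^{iK}(B)$ join a red sail to a blue sail. At each common vertex, the two sectors and two bigon angles close up. Their total angle is less than $4\pi$, so it is exactly $3\pi$. The two central quadrants have different colours and are not adjacent, so they are opposite.

Take an open stable prong of $z$, together with the two adjacent regions $\Omega$ and their sails. Modulo $f^K$ this is a compact annulus, bounded by one red edge and one blue edge. There is only one orbit of edges of each colour. We may therefore attach $B$ to these two edges, using powers of $f$. The result is a torus $\Sigma$ with charts to $S$ whose transition maps are powers of $f$. A partition of unity supplies a time coordinate, which immerses $\Sigma$ in $M$ transversely to the flow. The stated properties follow from the construction.

*Proof of 3.* The class of $\Sigma$ vanishes on $z$ but not on $q$, so $b_1(M)\ge2$. Since $f_*$ is symplectic, $\zeta$ is a polynomial of degree $2g-2$.

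By part 1, through any fixed degree (1) equals $(1-t^K)/(1-t^j)$ times factors $(1-t^{j'})^{-1}$. Any such factor would give a positive coefficient in a degree above $2g-2$. Hence
$$\zeta=\frac{1-t^K}{1-t^j},\qquad K-j=2g-2.\tag{6}$$

Since $h\to0$, the Nielsen–Thurston form of $f$ on the unmarked surface has no pseudo-Anosov piece. A bounded power of it is a multitwist along the canonical reduction system. For that power, the complementary pieces are distinct fixed point classes of negative index [JG]. By part 1, each corresponding class for $f$ contains a point of the orbit $z$. So the pieces are permuted transitively, and a power of $z$ is homotopic to a power of the Seifert fiber.

Let $K_1$ be the order of the map on the union of the pieces. Let $O$ be the quotient orbifold, and let $O^\circ$ be the complement of its cone points. Then
$$\zeta=(1-t^{K_1})^{-\chi(O^\circ)}\prod_{\text{cone points}}\frac1{1-t^{j_i}}\prod_{\text{flipped annuli}}\frac{1+t^{a_i}}{1-t^{a_i}}.$$
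Here each $j_i$ properly divides $K_1$. The last product is over orbits of reducing annuli whose sides are exchanged by the return map; their periods satisfy $2a_i\mid K_1$.

By (6), $\zeta$ has simple roots. Looking at a primitive $K_1$-th root of unity gives $\chi(O^\circ)=-1$. Looking at $t=1$ shows that there is exactly one cone point or flipped orbit in total. A flipped orbit would produce a double root. A torus with one cone point has no cyclic cover that is a surface. Hence $O$ is an annulus with one cone point, $M$ is a necklace, and $(K_1,j_1)=(K,j)$.

Finally, a class vanishing on $z$ vanishes on the two independent fiber slopes of the gluing torus. It therefore vanishes on the piece and is a multiple of $\xi$. Since $\Sigma$ meets $q$ once, it represents $\xi$. ∎

Define $b$ by $\beta(\ker\xi)=b\mathbb Z$, where $\ker\xi\subset H_1(M;\mathbb Z)$. The homology of the Seifert piece is generated by its boundary. So $b\mathbb Z$ is also the image under $\beta$ of the homology of the gluing torus. We have
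$$b\mid j,\qquad\gcd(b,n)=1,\qquad b\mid g-1.\tag{7}$$
The first statement is clear. The marked orbits have total $\xi$-value $1$ and total length $n$, so the second follows from the primitivity of $\beta$. For the third, $\xi$ has Thurston norm zero. The integral class $(\beta-n\xi)/b$ thus has norm $(2g-2)/b$, and this must be even.

We need two further lemmas.

**Lemma 7.** *Along an efficient sequence, there is $c>0$ such that every closed orbit with $\xi=2$ has period at least $(1+c)n$.*

*Proof.* Otherwise, along a subsequence, there are such orbits of period $m\le(1+o(1))n$. Lemma 4 gives pseudo-Anosov maps with $m/\nu$ marked points, where $\nu\in\{1,2\}$, and with entropy at most $h$. By (3), $\nu=1$ and the new sequence is efficient. Proposition 6 then says that its marked orbit has $\xi=\pm1$, a contradiction. ∎

**Lemma 8.** *Suppose an unstable prong and a stable prong of the orbit $z$ meet, at distances $X,Y>0$ along them. Fix a colour, and let $A$ be the value of $xy$ at its corners. Suppose $f^m$ carries the quadrant of that colour beside the stable prong to the one beside the unstable prong, and that $\lambda^m\ge XY/A+2$.*

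*Then $f^m$ has a fixed point in $\Omega$. As $m\to\infty$, its orbit follows the homoclinic orbit once and otherwise stays near $z$, in quadrants of the chosen colour.*

*Proof.* Put $u=X/(\lambda^m-1)$ and $v=Y/(\lambda^m-1)$. The rectangle $[0,u]\times[0,Y+v]$ beside the stable prong has area less than $A$. So it lies in $\Omega$, apart from the axes. Its image under $f^m$ is the rectangle $[0,X+u]\times[0,v]$ beside the unstable prong.

The two rectangles cross completely, in a $u\times v$ rectangle with a corner at the homoclinic point. This gives the fixed point. The last assertion follows since $u,v\to0$. ∎

## 5. Only one closed orbit misses the torus

### A reduction

Consider the pseudo-Anosov maps isotopic to $f$ on the unmarked surface, with entropy at most $h$, whose marked points form one orbit with $\xi=1$. By Lemma 4 applied to $q$, there is one with at most $n$ marked points. Choose one with the fewest.

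By (3), these maps again form an efficient sequence, with the same $M,\beta,\xi$ and $b$. By (7) and the monotonicity of $\Phi$, Theorem A follows if $\Phi(b,n,h)\ge1$ for the new maps. We replace $f$ by them, and choose $z$ and $Z$ afresh. By Lemma 4 and minimality:

> The marked set is $q$, and every orbit with $\xi=1$ has period at least $n$.

### The polynomial

Set
$$\Theta(t,w)=\prod_{\text{cycles }\gamma}\bigl(1-t^{\beta(\gamma)}w^{\xi(\gamma)}\bigr).$$
All $\xi(\gamma)$ are nonnegative, because $\Sigma$ is transverse to the flow. The product converges absolutely for $|t|<1/\lambda$ and $|w|\le1$.

By the twisted Lefschetz formula, $\Theta=\det(1-tf_*)$ on $H_1(S\setminus Z)$, with coefficients twisted by $w^\xi$ and by the orientation character of the foliation. This character is nontrivial around the 1-prongs, so the other homology groups vanish. Thus $\Theta$ is a polynomial. It is a Reidemeister torsion of the drilled mapping torus, so it is symmetric up to a signed monomial [F3, Mi]; compare [Mc1].

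Whenever $\beta+m\xi$ is dual to a cross-section, the degree of $\Theta(t,t^m)$ is $|\chi|$ of the section punctured at the orbits of $Z$. Its least positive root is the reciprocal of the dilatation.

Put $N=2g-2+|Z|\le2n+O(1)$. For $m\ge0$, the degree just described is $N+2m$, by Proposition 6. Together with the symmetry, this gives
$$\Theta=\Theta_0(t)-wR(t)\pm w^2t^N\Theta_0(1/t),\qquad R(t)=\pm t^NR(1/t),\tag{8}$$
with the same sign in both places.

The series $C=R/\Theta_0=\sum c_mt^m$ counts the cycles with $\xi=1$. It starts in degree exactly $n$. Hence $N=2n+O(1)$ with $N\ge 2n$, and $R$ is supported in degrees $[n,N-n]$.

**Proposition 9.** $\Theta_0=1-t^K$. *That is, $z$ is the only closed orbit with $\xi=0$.*

*Proof.* Write $\Theta_0=(1-t^K)P$, where $P=\sum p_it^i$ is the product over the other cycles with $\xi=0$. Suppose $P\ne1$ along a subsequence. By Proposition 6(1), $d=\deg\Theta_0\ge n^{1-o(1)}$. We will find another cross-section that violates Lemma 7.

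*Step 1: a short orbit with $\xi=2$.* By (8), $\Theta$ contains the monomial $w^2t^{N-d}$. Since $N-d<2n$, it cannot arise from two cycles with $\xi=1$, or from one such orbit traversed twice. So some orbit $\gamma$ with $\xi(\gamma)=2$ has period at most $N-d$. Lemma 7 gives $d\le(1-c)n$ for some $c>0$.

The support of $\log\Theta$ lies in the semigroup generated by the support of $\Theta-1$. Hence every loop that traverses a closed orbit outside $Z$ and has $\xi\ge2$ has length at least $N-d$.

*Step 2: the series $R/(1-t^K)$ has nonnegative coefficients and is not a polynomial.* This series equals $CP$, so it agrees with $C$ through degree $n+n^{2/3}$. Its coefficients are $K$-periodic beyond degree $n+O(1)$. So they are nonnegative, and it suffices to find $m=n+\sqrt n+O(1)$ with $c_m>0$.

The period $n_p$ of $p$ is $n+O(1)$. Put $\rho=\lambda^{n_p}$. Take the red and blue marks $(x,y),(x',y')$ from Proposition 6(2), and let $A=\max(xy,x'y')$. The map $f^{n_p}$ sends them to marks $(\rho x,y/\rho)$ and $(\rho x',y'/\rho)$ at the same point.

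Consider two of these four rectangles whose central quadrants are equal or adjacent. Their far sides lie on prongs of $z$. Extended if necessary, two of these sides meet in a homoclinic point. For this point, $X$ is at most the sum of the widths and $Y$ is at most the sum of the heights.

If $f^{n_p}$ fixes the quadrants, use a mark of area $A$ and its image. This gives $XY\le(\rho+3)A$. Otherwise $f^{n_p}$ rotates by a third of a turn, so the image of each mark is adjacent to the other mark. The two pairs give
$$XY\le xy+x'y'+2\sqrt{xyx'y'}\,\cosh\bigl(\log\rho\pm(\tau-\tau')\bigr).$$
Since $|\tau-\tau'|<\ell\le2\log\rho$, one of the two bounds is again at most $(\rho+3)A$.

Lemma 8 now gives a fixed point of $f^m$ in $\Omega$ for all $m$ in one residue class modulo $K$ with $\lambda^m\ge\rho+5$. Since $\rho h\ge c_g$, we can take $m=n+\sqrt n+O(1)$. The corresponding loop meets $\Sigma$, and it has $\xi<2$ by Step 1. So $c_m>0$.

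*Step 3: bounds on $P$.* For $0<t<t_0=1/\lambda$, the quadratic $\Theta/\Theta_0$ has no zeros in $|w|\le1$. Hence $C(t)\le2$. By Step 2,
$$\frac1{P(t)}\le\frac{2(1-t^K)}{t^{n+O(1)}}.$$
The series $1/P$ has nonnegative coefficients, and they dominate the $|p_i|$. Letting $t\to t_0$ gives
$$\sum_i|p_i|t_0^i\le\frac1{P(t_0)}=O(\lambda^nh)\le n^{o(1)}.\tag{9}$$
The integers $p_i$ are $K$-periodic for $i\ge d$. If they were not eventually zero, the sum would be at least $t_0^{d+K}/(1-t_0^K)\ge n^{c-o(1)}$. So $P$ is a polynomial of degree $d-K$, and $\sum|p_i|\le\lambda^dn^{o(1)}$.

*Step 4: changing the cross-section.* Choose $n'\in[d,d+b)$ with $n'\equiv n\pmod b$. The class $\beta'=\beta-(n-n')\xi$ is primitive. It is positive on every nonconstant monomial of $\Theta$, and hence on every cycle. It therefore gives a pseudo-Anosov map of genus $g$ with $n'$ marked points.

With $P^*(t)=t^{d-K}P(1/t)$, we have
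$$\frac{\Theta(t,t^{n'-n})}{\Theta_0(t)}=1-t^{n'-n}C(t)\mp t^{N-d-2n+2n'}\,\frac{P^*(t)}{P(t)}.$$
Fix $\theta>0$ and let $0<t\le n^{-(1+\theta)/n'}$, so that $t<t_0$. Since $C(t)/t^n$ is increasing, the second term is at most $2t^{n'}\lambda^n=o(1)$ in absolute value. By Step 3, the third is at most $t^{n'}\lambda^dn^{o(1)}=o(1)$. So there is no root in this range.

Since $\theta$ is arbitrary and $\log n'\sim\log n$, the new maps form an efficient sequence. But $\xi(\gamma)=2$, and
$$\beta'(\gamma)\le N-d-2(n-n')=n'+O(1).$$
This contradicts Lemma 7. ∎

## 6. Proof of Theorem A

By Proposition 9, $Z$ consists of the orbits $z,p,q$. The formula $\sum(k_x-2)=4g-4$ and (6) give $n_p=n+K$, and so $N=2n+2K$. It remains to count the orbits with $\xi=1$.

**An embedded torus.** Oriented cut-and-paste [F4] makes $\Sigma$ embedded and keeps it transverse to the flow. Each component misses $z$ and meets some closed orbit, so it represents a positive multiple of $\xi$. Thus $\Sigma$ is connected. It meets the singular orbits in one 1-prong and one 3-prong, so it is a torus by Poincaré–Hopf. Being nonseparating, it is incompressible, and we may take it as the gluing torus.

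Every orbit other than $z$ meets $\Sigma$. To see this, take a fine Markov partition and keep only the transitions used by orbits missing $\Sigma$. Closed paths in the resulting graph code closed orbits missing $\Sigma$, so they code $z$. An orbit missing $\Sigma$ is therefore asymptotic to $z$ in both directions. If it were not $z$, Lemma 8 would give another closed orbit missing $\Sigma$.

Consequently, the first intersections of the unstable prongs of $z$ with $\Sigma$ form a simple closed curve $c^u$. The last intersections of the stable prongs form a simple closed curve $c^s$. Both curves are homotopic to $z^k$ in the Seifert piece, from opposite sides of $\Sigma$. So they are the two fiber slopes. In particular they are not parallel, and both have length $K$. In $H_1(\Sigma)$, write
$$c^u-c^s=rv,\qquad r\ge1,$$
where $v$ is primitive and $\beta(v)=0$.

**Counting orbits.** Each point of $c^u\cap c^s$ is a homoclinic orbit crossing $\Sigma$ once. In the universal cover of $\Sigma$, every lift of $c^u$ meets every lift of $c^s$. Up to deck transformations, these pairs of lifts are indexed by $H_1(\Sigma)/\langle c^u,c^s\rangle$. This group has order $rK/b$, and $\beta$ maps it $r$-to-one onto $b\mathbb Z/K\mathbb Z$.

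For two intersection points, the residue classes of $m$ in Lemma 8 differ by $\beta$ of a loop that joins them along $c^u$ and returns along $c^s$. Apply Lemma 8 with both colours. For large $m$ the resulting orbits are distinct and have $\xi=1$, so their periods are congruent to $n$ modulo $b$. Thus
$$c_m\ge2r\qquad\text{for all large }m\equiv n\pmod b.$$
Since $C=R/(1-t^K)$, this gives $R(1)>0$. The sign in (8) is therefore $+$.

Now $c_m$ is the sum of the coefficients $R_i$ with $i\le m$ and $i\equiv m\pmod K$. By the symmetry of $R$, the remaining coefficients in that residue class sum to $c_{N-K-m}$. Hence
$$c_m+c_{2n+K-m}\ge2r\qquad\text{for every }m\equiv n\pmod b.\tag{10}$$
At $t=1/\lambda$, the equation $\Theta(t,1)=0$ reads
$$1-t^{2n+K}=C(t).\tag{11}$$

**The case $r\ge2$.** By (10) and (11), $1\ge4t^{n+K}/(1-t^b)$. So $bh\lambda^n\ge4-o(1)$, and
$$\Phi(b,n,h)=(1+o(1))\,bh\lambda^n/2>1.$$

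**The case $r=1$.** We first show that $j=b$. On the Seifert piece, $\beta$ modulo $j$ vanishes on the regular and singular fibers. So it is a multiple $u\alpha$ of the class $\alpha$ dual to a vertical annulus joining $c^s$ to $c^u$. Restricting to the two sides of $\Sigma$ gives
$$\beta\equiv u\langle c^s,\cdot\rangle\equiv u\langle c^u,\cdot\rangle\pmod j.$$
The first congruence gives $\gcd(u,j)=b$. The second gives $j\mid ur=u$. Thus $j=b$ and $K=2g-2+b$.

The least $m\equiv n\pmod b$ exceeding $n+K/2$ is then $n+b+g-1$. In (10), each pair $\{m,\,2n+K-m\}$ contributes to $C(t)$ at least twice the smaller of its two powers of $t$. Since $c_n\ge1$, the pair $\{n,n+K\}$ contributes at least $t^n+t^{n+K}$. By (11),
$$1-t^{2n+K}\ge t^n-t^{n+K}+\frac{2t^{n+b+g-1}}{1-t^b}.$$
This says that the right side of (5) is nonnegative, which is the inequality $\Phi(b,n,h)\ge1$.

In both cases $\Phi(b,n,h)\ge1$. By the reduction in §5, the same inequality holds for every efficient sequence, and in particular for the minimizers. By (7), it remains true when $b$ is increased to the largest divisor of $g-1$ coprime to $n$. Together with the examples of §3, this proves Theorem A. ∎
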